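\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.5cm,right=2.5cm,top=2.9cm,bottom=2.9cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rad}{\mathrm{rad}}
\DeclareMathOperator{\dive}{div}

\title[Best constants in Coulomb--Sobolev inequalities]{Best constants and symmetry breaking for Gagliardo--Nirenberg inequalities in Coulomb--Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the best constant and all optimizers for a Coulomb--Sobolev interpolation inequality in each dimension $d\ge3$, and for Lions' endpoint inequality in $\R^4$. These optimizers are radial. For other exponents, again in each dimension $d\ge3$, we prove that optimizers exist and none of them is radial. We also show that the best constant in Lions' original inequality in $\R^3$ is attained.
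\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the optimizers of Gagliardo--Nirenberg inequalities in Coulomb--Sobolev spaces. The exponents for which these inequalities hold were determined in \cite{MMV,BGMMV,MN1}, and Mallick and Nguyen \cite{MN2} found the optimal range for radial functions in $\dot W^{s,p}$. Much less is known about the best constants and the shape of the optimizers. We study these questions for the Dirichlet integral and the Coulomb kernel, that is, for $s=1$ and $p=\alpha=2$ in the notation of \cite{MN2}.

Let $d\ge3$ and $q>1$, and let $G(x)=\big((d-2)|\mathbb S^{d-1}|\big)^{-1}|x|^{2-d}$ be the Green function of $-\Delta$. For real-valued $g$ and for $\rho\ge0$, set
\[
\cA(g)=\int_{\R^d}|\nabla g|^2,\qquad
\cB(\rho)=\int_{\R^d}\int_{\R^d}G(x-y)\rho(x)\rho(y)\,dx\,dy=\int_{\R^d}|\nabla G*\rho|^2 .
\]
The Coulomb--Sobolev space $\cE^q(\R^d)$ consists of the weakly differentiable functions for which the norm $\cA(g)^{1/2}+\cB(|g|^q)^{1/(2q)}$ is finite. We write $2^*=\frac{2d}{d-2}$ and $\cD=2(d+2)-2q(d-2)$. Our starting point is the following result.

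\begin{thm}[{\cite[Theorems 1 and 2]{MMV}}]\label{thm-known}
Assume that $\cD\ne0$ and that $\gamma$ lies in the closed interval with endpoints $q+1$ and $2^*$. Set
\[
\beta_1=\frac{\gamma(d+2)-2qd}{\gamma\cD},\qquad \beta_2=\frac{2d-\gamma(d-2)}{\gamma\cD}.
\]
There is a constant $K$ such that
\begin{equation}\label{CS}
\int_{\R^d}|g|^\gamma\le K\,\cA(g)^{\beta_1\gamma}\,\cB(|g|^q)^{\beta_2\gamma}\quad\text{for all }g\in\cE^q(\R^d).
\end{equation}
If $\gamma$ is not an endpoint of the interval, the best constant is attained.
\end{thm}

We denote the best constant by $K(d,q,\gamma)$, and the best constant for radial functions by $K_\rad(d,q,\gamma)$. At the endpoint $\gamma=q+1$, inequality \eqref{CS} reads
\begin{equation}\label{Lions}
\int_{\R^d}|g|^{q+1}\le K\,\cA(g)^{1/2}\,\cB(|g|^q)^{1/2}.
\end{equation}
This holds with $K=1$, also when $\cD=0$, because the left-hand side equals $\int\nabla|g|\cdot\nabla (G*|g|^q)$. For $d=3$ and $q=2$ it is the inequality that Lions \cite{Lions} introduced in Hartree--Fock theory; see \cite{CDSS} for the role of its best constant. Up to scaling, the optimizers of \eqref{CS} with $\gamma\neq 2^*$ are the ground states of the Schr\"odinger--Poisson--Slater equation
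\begin{equation}\label{SPS}
-\Delta g+(G*|g|^q)|g|^{q-2}g=\mu|g|^{\gamma-2}g\quad\text{in }\R^d,
\end{equation}
studied in \cite{Ruiz,IR,MMV}.

Symmetric decreasing rearrangement decreases $\cA$ but increases $\cB$, so it gives no information on \eqref{CS}. Mercuri, Moroz, and Van Schaftingen \cite[Section 1.5]{MMV} asked whether the optimizers are radial and unique. Bellazzini, Ghimenti, Mercuri, Moroz, and Van Schaftingen \cite[Section 1.5]{BGMMV} asked whether $K=K_\rad$, and suggested that this might fail near $\gamma=q+1$. We show that both answers occur in every dimension $d\ge3$.

Let $S=\frac{d(d-2)}4|\mathbb S^d|^{2/d}$ be the best constant in Sobolev's inequality $S\|g\|_{L^{2^*}}^2\le\cA(g)$.

\begin{thm}\label{thm-sharp}
Let $d\ge3$ and $q=\frac{d+2}{d-1}$. For all $g\in\cE^q(\R^d)$,
\begin{equation}\label{sharp}
\int_{\R^d}|g|^{\frac{2(d+1)}{d-1}}\le\frac{d(d-2)}{(d-1)^2}\,S^{-\frac d{d+2}}\,\cA(g)\,\cB(|g|^q)^{\frac2{d+2}}.
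\end{equation}
Equality holds if and only if $g=c\,(\lambda^2+|x-x_0|^2)^{-\frac{d-1}2}$ with $c\in\R$, $\lambda>0$, and $x_0\in\R^d$.
\end{thm}

\begin{remark}
For $d=3$, \eqref{sharp} reads $\int g^4\le\big(\frac3{8\pi^2}\big)^{2/5}\cA(g)\,\cB(|g|^{5/2})^{2/5}$, with optimizer $(1+|x|^2)^{-1}$. For $d=4$ it is the case $q=2$, $\gamma=10/3$ of \eqref{CS}.
\end{remark}

\begin{remark}
For $0\ne g\in\cE^q\cap L^{2d/(d-1)}$, inequality \eqref{sharp} can be written as
\[
\frac{d(d-2)}{(d-1)^2S}\,\frac{\cA(g)\big(\int|g|^{\frac{2d}{d-1}}\big)^{2/d}}{\int|g|^{\frac{2(d+1)}{d-1}}}
\ge\Bigg(\frac{\big\||g|^q\big\|^2_{L^{2d/(d+2)}}}{S\,\cB(|g|^q)}\Bigg)^{\frac2{d+2}}.
\]
The right-hand side is at least $1$ by the sharp Hardy--Littlewood--Sobolev (HLS) inequality. That the left-hand side is at least $1$ is one of the sharp inequalities of del Pino and Dolbeault \cite{DD}. Theorem \ref{thm-sharp} therefore strengthens that inequality by a power of the HLS quotient.
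\end{remark}

The second result is the sharp form of Lions' inequality in dimension four.

\begin{thm}\label{thm-four}
For all $g\in\cE^2(\R^4)$,
\begin{equation}\label{four}
\Big(\int_{\R^4}|g|^3\Big)^2\le\frac{27}{32}\,\cA(g)\,\cB(g^2).
\end{equation}
Equality holds if and only if $g=c\,(\lambda^2+|x-x_0|^2)^{-2}$ with $c\in\R$, $\lambda>0$, and $x_0\in\R^4$.
\end{thm}

\begin{remark}
The corresponding ground state of \eqref{SPS} is $8\sqrt3\,(1+|x|^2)^{-2}$, with $\mu=4/\sqrt3$.
\end{remark}

The third result shows that radial symmetry is not a general property of \eqref{CS}.

\begin{thm}\label{thm-break}
Let $d\ge3$. There exists $q_0(d)>\frac{d+2}{d-2}$ with the following property. Assume that either
\begin{equation}\label{cd1}
q=\frac{k+2}{k-2}\quad\text{for an integer $k$ with }3\le k<d,
\end{equation}
or
\begin{equation}\label{cd2}
q\ge q_0(d).
\end{equation}
Then there is $\gamma_0\in(2^*,q+1)$ such that
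\[
K_\rad(d,q,\gamma)<K(d,q,\gamma)\quad\text{for }\gamma_0<\gamma\le q+1 .
\]
In particular, for $\gamma_0<\gamma<q+1$ optimizers of \eqref{CS} exist, and none is radial about any point.
\end{thm}

\begin{remark}
Taking $k=6$ in \eqref{cd1} gives symmetry breaking for the usual Hartree energy, $q=2$, in all dimensions $d\ge7$. Condition \eqref{cd2} gives symmetry breaking in $\R^3$.
\end{remark}

The existence theorems in \cite{BFV,MMV,BGMMV} exclude $\gamma=q+1$ unless the functions are assumed to be radial, as in \cite{IR}. At this exponent, a sum of distant copies of an almost optimal function is again almost optimal. Optimizing sequences are therefore not compact, even modulo the invariances. Nevertheless, we have the following result.

\begin{thm}\label{thm-exist}
The best constant $K(3,2,3)$ in Lions' inequality in $\R^3$ is attained by a nonnegative function in $H^1(\R^3)\cap L^\infty(\R^3)$.
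\end{thm}

The best constant in \eqref{CS} is given by the classical theory in two cases: when $\gamma=2^*$, where $\cB$ is absent, and when $\cD=0$, where the Sobolev optimizers give equality in \eqref{Lions} with $K=1$. To our knowledge, no other value of $K$ was known, nor any case where $K\ne K_\rad$. For related problems, Ruiz \cite{Ruiz} found nonradial minimizers on large balls, for exponents at which \eqref{CS} fails, and Georgiev, Prinari, and Visciglia \cite{GPV} proved the symmetry of minimizers with small prescribed mass. We do not decide whether the optimizers are radial when $d=3$ and $q=2$, and we do not treat $s<1$.

\medskip
We now describe the proofs. Along the fast diffusion equation $\partial_t\rho=\Delta\rho^m$, the derivative of $\cB(\rho)$ is the local quantity $-2\int\rho^{1+m}$. Carlen, Carrillo, and Loss \cite{CCL} and Dolbeault \cite{Dol} used this fact to prove sharp upper bounds on $\cB$. We use it to prove sharp lower bounds. This use was suggested by the work of Chodosh and Gianocca \cite{CG} on the liquid drop model, where the repulsive term is made explicit by a capacitary argument.

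For Theorem \ref{thm-sharp} we take $m=\frac{d-2}{d+2}$, which is the Yamabe flow, and estimate the extinction time from both sides. Other bounds on this time appear in \cite{Dol}. Our upper bound comes from the HLS inequality. Our lower bound comes from a convexity property of the flow, which we derive from Obata's identity \cite{Obata}. For Theorem \ref{thm-four} we take $m=3/4$ and write the dissipation of the deficit as a sum of squares, in the spirit of the Bakry--\'Emery method \cite{BE}.

For Theorem \ref{thm-break}, a truncated Pohozaev identity keeps $K_\rad(d,q,q+1)$ away from $1$, and functions concentrated near an affine subspace or near a sphere of codimension two do better. For Theorem \ref{thm-exist}, we select an optimizing sequence through an obstacle problem and bound the mass of its limit by a cutting argument. Such arguments go back to \cite{LO,FKN}, and the problem is analogous to that of the least energy per unit mass of a liquid drop \cite{FL}.

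\medskip
Theorems \ref{thm-sharp} and \ref{thm-four} are proved in Section \ref{sect-sharp}, Theorem \ref{thm-break} in Section \ref{sect-break}, and Theorem \ref{thm-exist} in Section \ref{sect-exist}.

\section{Best constants and optimizers}\label{sect-sharp}

We first collect the common tools, and then prove Theorems \ref{thm-sharp} and \ref{thm-four}.

\subsection{Preliminaries}

We use Lieb's theorem \cite{Lieb}: for nonnegative, nonzero $\rho\in L^{2d/(d+2)}(\R^d)$,
\begin{equation}\label{HLS}
H(\rho):=\cB(\rho)^{-\frac d{d+2}}\int_{\R^d}\rho^{\frac{2d}{d+2}}\ge S^{\frac d{d+2}},
\end{equation}
with equality if and only if $\rho=c\,(\lambda^2+|x-x_0|^2)^{-(d+2)/2}$. Since $G$ is bounded below on bounded sets, we also have
\begin{equation}\label{local}
\int_{B_L}\rho\le C_L\,\cB(\rho)^{1/2}\quad\text{for all }\rho\ge0 .
\end{equation}
If $g_n\to g$ in $\cE^q$, then all three integrals in \eqref{CS} converge, and $|g_n|^q\to|g|^q$ in $L^1_{\rm loc}$ by \eqref{local}.

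Replacing $g$ by $|g|$ changes none of these integrals. Moreover, if $|g|$ is smooth and positive, then $g/|g|\in H^1_{\rm loc}$ takes only the values $\pm1$ and so is constant. It therefore suffices to prove all our results for $g\ge0$.

\begin{lemma}\label{lem-dense}
Every nonnegative $g\in\cE^q(\R^d)$ is the limit in $\cE^q(\R^d)$ of nonnegative functions $\varphi_n\in C_c^\infty(\R^d)$. They can be chosen radial if $g$ is radial.
\end{lemma}

\begin{proof}
By \cite[Section 2]{MMV}, there are $\psi_n\in C^\infty_c$ with $\psi_n\to g$. Then $|\psi_n|\to g$ as well, because $\big||\psi_n|-g\big|\le|\psi_n-g|$ and $\nabla|\psi_n|\rightharpoonup\nabla g$ in $L^2$ with convergence of the norms. Now mollify $|\psi_n|$ and, in the radial case, average over rotations.
\end{proof}

We call $v\in C^\infty(\R^d)$ \emph{admissible} if
\[
v\ge c\,(1+|x|^2)\quad\text{for some $c>0$},\qquad|\nabla^jv|\le C_j(1+|x|)^{2-j}\quad\text{for all }j\ge0 .
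\]
For time-dependent functions we require these bounds locally uniformly in time. Set
\[
R=v\Delta v-\frac d2|\nabla v|^2,\qquad E=\nabla^2v-\frac{\Delta v}d\,\mathrm{Id}.
\]
The metric $v^{-2}dx^2$ has scalar curvature $2(d-1)R$.

\begin{lemma}\label{lem-id}
Let $v$ be admissible. Then
\begin{gather}
\int v^{-d-1}R=\frac d2\int v^{-d-1}|\nabla v|^2,\label{id1}\\
\int v^{-d}\,\nabla v\cdot\nabla R=\int v^{-d-1}\Big(\frac d2|\nabla v|^2R-R^2\Big)=-\frac d{d-1}\int v^{1-d}|E|^2.\label{id2}
\end{gather}
If $d=4$, then with $a=\Delta v$ and $b=|\nabla v|^2/v$,
\begin{equation}\label{id3}
\int v^{-5}(a-3b)(a-4b)=\frac23\int v^{-5}|E|^2+\frac12\int v^{-7}R^2 .
\end{equation}
\end{lemma}

\begin{proof}
All vector fields whose divergence is integrated below are $O(|x|^{3-2d})$, so there are no boundary terms. We have
\[
\dive(v^{-d}\nabla v)=v^{-d-1}\Big(R-\frac d2|\nabla v|^2\Big).
\]
Integrating this against $1$ and against $R$ gives \eqref{id1} and the first equality in \eqref{id2}. From $\nabla R=v\nabla\Delta v-dE\nabla v$ and $\dive E=\frac{d-1}d\nabla\Delta v$ we obtain Obata's identity
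\[
\dive(v^{1-d}E\nabla v)=v^{1-d}|E|^2+\frac{d-1}d\,v^{-d}\,\nabla v\cdot\nabla R,
\]
which completes the proof of \eqref{id2}.

Let $d=4$. Then
\begin{align*}
\dive\big(v^{-5}(\nabla^2v\,\nabla v-a\nabla v)\big)&=v^{-5}\big(|E|^2-\tfrac34a^2+5ab\big)-5v^{-6}\,\nabla^2v(\nabla v,\nabla v),\\
\dive\big(v^{-5}b\,\nabla v\big)&=v^{-5}(ab-6b^2)+2v^{-6}\,\nabla^2v(\nabla v,\nabla v).
\end{align*}
Adding $5/2$ times the second line to the first and integrating, we get
\[
\int v^{-5}|E|^2=\int v^{-5}\Big(\frac34a^2-\frac{15}2ab+15b^2\Big).
\]
Now \eqref{id3} follows from $R=v(a-2b)$ and
\[
(a-3b)(a-4b)=\frac23\Big(\frac34a^2-\frac{15}2ab+15b^2\Big)+\frac12(a-2b)^2.\qedhere
\]
\end{proof}

We will consider smooth positive solutions of
\begin{equation}\label{FD}
\partial_t\rho=\Delta\rho^m,\qquad0<m<1,
\end{equation}
for which $\rho=O(|x|^{-d-2})$ and $\nabla^j\rho^m=O(|x|^{2-d-j})$, $j\le2$, locally uniformly in time. For these, Green's formula gives
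\begin{equation}\label{dB}
\frac d{dt}\cB(\rho)=2\int(G*\rho)\,\Delta\rho^m=-2\int\rho^{1+m}.
\end{equation}
The next lemma is used for the cases of equality.

\begin{lemma}\label{lem-cont}
Let $\rho_n$ be such solutions on $[0,s_n]$, where $s_n\to0$. Assume that $\rho_n(0)=g_n^q$ and $g_n\to g$ in $\cE^q(\R^d)$. Then $\rho_n(s_n)\to g^q$ in the sense of distributions.
\end{lemma}

\begin{proof}
By \eqref{dB} and \eqref{local}, the functions $\rho_n(t)^m\le1+\rho_n(t)$ are bounded in $L^1_{\rm loc}$, uniformly in $n$ and $t$. Hence, for $\varphi\in C_c^\infty$,
\[
\Big|\int\big(\rho_n(s_n)-g_n^q\big)\varphi\Big|\le\int_0^{s_n}\!\!\int\rho_n^m|\Delta\varphi|\le C_\varphi\, s_n\to0 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm-sharp}}

Here $q=\frac{d+2}{d-1}$, $\gamma=\frac{2(d+1)}{d-1}$, and $m=\frac{d-2}{d+2}$. In Steps 1--3 we assume that
\begin{equation}\label{class}
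g=v_0^{-\frac{d-1}2},\quad\text{where $v_0^{-2}dx^2$ extends to a smooth metric on }\mathbb S^d=\R^d\cup\{\infty\}.
\end{equation}

\medskip\noindent\emph{Step 1: the flow.}
With $\rho=v^{-(d+2)/2}$, equation \eqref{FD} with initial datum $g^q$ becomes
\begin{equation}\label{Yam}
\partial_tv=m\,vR,\qquad v(0)=v_0 .
\end{equation}
Up to a constant factor in time, this is the Yamabe flow of the metric $v^{-2}dx^2$ on $\mathbb S^d$. By Ye's theorem \cite{Ye}, the volume-normalized Yamabe flow of any smooth metric conformal to the round one exists for all times and converges smoothly to a metric of constant positive scalar curvature; see also \cite{dPS}. Undoing the normalization, we obtain a time $t_*\in(0,\infty)$ and a solution of \eqref{Yam} such that $(1+|x|^2)/v$ is smooth and positive on $\mathbb S^d\times[0,t_*)$ and tends to $0$ uniformly as $t\to t_*$. In particular $v$ is admissible on $[0,t_*)$, and both $\cB(\rho(t))$ and
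\[
T(t):=\int v^{-d-1}
\]
tend to $0$ as $t\to t_*$.

\medskip\noindent\emph{Step 2: a lower bound on $t_*$.}
Set $N(t)=\int v^{-d-1}R$. By \eqref{Yam} and \eqref{id1},
\[
T'=-m(d+1)N,\qquad N=\frac d2\int v^{-d-1}|\nabla v|^2 .
\]
Thus $T(0)=\int g^\gamma$ and $N(0)=\frac{2d}{(d-1)^2}\cA(g)$. Differentiating the last expression for $N$ and using \eqref{id2}, we find
\begin{align*}
\frac{N'}m&=-(d-1)\,\frac d2\int v^{-d-1}|\nabla v|^2R+d\int v^{-d}\,\nabla v\cdot\nabla R\\
&=-(d-1)\int v^{-d-1}R^2-\frac d{d-1}\int v^{1-d}|E|^2 .
\end{align*}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{dN}
N'\le-m(d-1)\,N^2/T .
\end{equation}
Let $y=T^{2/(d+1)}$. Then $y'=-2m\,T^{-\frac{d-1}{d+1}}N$, and
\[
y''=-2m\,T^{-\frac{d-1}{d+1}}\big(N'+m(d-1)N^2/T\big)\ge0 .
\]
So $y$ is convex. Since it tends to $0$ at $t_*$, we have $y(0)+t_*y'(0)\le0$, that is,
\begin{equation}\label{lower}
t_*\ge\frac{T(0)}{2mN(0)}=\frac{d+2}4\,\frac{(d-1)^2}{d(d-2)}\,\frac{\int g^\gamma}{\cA(g)} .
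\end{equation}

\medskip\noindent\emph{Step 3: an upper bound on $t_*$.}
Since $1+m=\frac{2d}{d+2}$, \eqref{dB} gives $\frac d{dt}\cB(\rho)^{2/(d+2)}=-\frac4{d+2}H(\rho)$. We integrate over $(0,t_*)$ and use \eqref{lower} and \eqref{HLS}:
\begin{equation}\label{deficit}
\cB(g^q)^{\frac2{d+2}}-S^{\frac d{d+2}}\,\frac{(d-1)^2}{d(d-2)}\,\frac{\int g^\gamma}{\cA(g)}
\ge\frac4{d+2}\int_0^{t_*}\Big(H(\rho(t))-S^{\frac d{d+2}}\Big)dt\ge0 .
\end{equation}
This is \eqref{sharp} for the functions \eqref{class}.

\medskip\noindent\emph{Step 4: general functions and equality.}
Let $0\le g\in\cE^q$ be nonzero, and take $\varphi_n$ from Lemma \ref{lem-dense}. The functions $g_n=\varphi_n+\frac1n(1+|x|^2)^{-(d-1)/2}$ satisfy \eqref{class} and converge to $g$. This proves \eqref{sharp}.

If $v_0=c\,(\lambda^2+|x-x_0|^2)$, then $R$ is constant in $x$, $E=0$, and $v(t)$ is a multiple of $v_0$. Equality then holds in \eqref{dN} and \eqref{HLS} at all times, and hence in \eqref{sharp}.

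Conversely, assume that $g$ gives equality in \eqref{sharp}, and let $\rho_n$ be the flow starting from $g_n^q$. By \eqref{lower}, the extinction times are bounded away from $0$. The left-hand side of \eqref{deficit} for $g_n$ tends to $0$. We can therefore choose $s_n\to0$ with $H(\rho_n(s_n))\to S^{d/(d+2)}$. By Lemma \ref{lem-cont}, weak lower semicontinuity, and the bound $\cB(\rho_n(s_n))\le\cB(g_n^q)$,
\[
\int(g^q)^{\frac{2d}{d+2}}\le\liminf_{n\to\infty}\int\rho_n(s_n)^{\frac{2d}{d+2}}\le\big(S\,\cB(g^q)\big)^{\frac d{d+2}} .
\]
Thus $g^q$ gives equality in \eqref{HLS}, and $g$ has the stated form. \qed

\subsection{Proof of Theorem \ref{thm-four}}

Here $d=4$, $q=2$, and $m=3/4$. Set
\[
\cF(g)=\cA(g)+\frac32\,\cB(g^2)-\frac83\int|g|^3 .
\]
The function $\tau^{-2}\cF(\tau g)$ is a quadratic polynomial in $\tau>0$. Its discriminant shows that \eqref{four} is equivalent to $\cF\ge0$ on $\cE^2(\R^4)$. It also shows that a nonzero $g$ gives equality in \eqref{four} if and only if $\cF(\tau g)=0$ for some $\tau>0$.

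\medskip\noindent\emph{Step 1: the flow.}
Let $g=v_0^{-2}$ with $v_0$ admissible. With $\rho=v^{-4}$ and the notation of Lemma \ref{lem-id}, equation \eqref{FD} becomes
\begin{equation}\label{FDv}
\partial_tv=\frac34\,v\,(a-4b).
\end{equation}
It has the Barenblatt solutions
\[
V_c(x,t)=c\,(1+6ct)+\frac{c\,|x|^2}{1+6ct},\qquad c>0 .
\]
The Cauchy problem for \eqref{FD} with datum $g^2$ has a unique global solution, and the comparison principle holds \cite{HP}. Hence $V_c\le v\le V_{c'}$ for suitable $c,c'>0$.

For $L\ge1$, the functions $L^8\rho(Lx,t)$ also solve \eqref{FD}. On $\{1/2<|x|<4\}\times[0,t_0]$ they are bounded above and away from $0$, and their initial values are bounded in every $C^j$, uniformly in $L$. The local H\"older and Schauder estimates for uniformly parabolic equations \cite{LSU}, applied to these functions and to $\rho$ on $B_2$, show that $v$ is smooth and admissible on $[0,\infty)$. Finally,
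\begin{equation}\label{decay}
\int v^{-6}\le\int V_c^{-6}=O(t^{-2})\quad\text{as }t\to\infty .
\end{equation}

\medskip\noindent\emph{Step 2: the dissipation.}
Let $h=v^{-2}$, so that $\rho=h^2$ and $h(0)=g$. We have $\Delta h=-2v^{-3}(a-3b)$ and, by \eqref{FDv}, $\partial_th=-\frac32v^{-2}(a-4b)$. By \eqref{id3},
\begin{equation}\label{dA}
\frac d{dt}\cA(h)=-6\int v^{-5}(a-3b)(a-4b)=-4\int v^{-5}|E|^2-3\int v^{-7}R^2 .
\end{equation}
An integration by parts gives $\int v^{-6}a=6\int v^{-6}b$. Hence
\[
\frac d{dt}\int h^3=-\frac92\int v^{-6}(a-4b)=-9\int v^{-6}b=-\frac94\int v^{-7}R .
\]
By \eqref{dB}, $\frac d{dt}\cB(h^2)=-2\int v^{-7}$. Adding the three contributions, we obtain
\[
\frac d{dt}\cF(h)=-4\int v^{-5}|E|^2-3\int v^{-7}(R-1)^2 .
\]
By \eqref{decay}, $\liminf_{t\to\infty}\cF(h(t))\ge0$. Therefore
\begin{equation}\label{deficit4}
\cF(g)\ge4\int_0^\infty\!\!\int v^{-5}|E|^2\,dx\,dt\ge0 .
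\end{equation}
Every nonnegative $g\in\cE^2(\R^4)$ is the limit of functions $g_n=\varphi_n+\frac1n(1+|x|^2)^{-2}$, with $\varphi_n$ from Lemma \ref{lem-dense}. Since $g_n^{-1/2}$ is admissible, \eqref{four} follows.

\medskip\noindent\emph{Step 3: equality.}
For $g=(1+|x|^2)^{-2}$ one has $G*g^2=\frac1{24}\big((1+|x|^2)^{-1}+(1+|x|^2)^{-2}\big)$, and
\[
\int g^3=\frac{\pi^2}{20},\qquad\cA(g)=\frac{8\pi^2}{15},\qquad\cB(g^2)=\frac{\pi^2}{180}.
\]
So equality holds in \eqref{four} for this function, and hence for its multiples, translates, and dilates.

Conversely, let $g\ge0$ be nonzero with $\cF(g)=0$. Then $g$ minimizes $\cF$, so
\[
-\Delta g+(3\,G*g^2-4g)\,g=0 .
\]
The potential belongs to $L^4_{\rm loc}(\R^4)$. By Harnack's inequality and elliptic regularity, $g$ is positive and smooth.

Let $v_n$ be the flow starting from $g_n^{-1/2}$, and let $E_n$ be its trace-free Hessian. Since $\cF(g_n)\to0$, \eqref{deficit4} provides times $s_n\to0$ such that
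\begin{equation}\label{Ezero}
\int v_n^{-5}|E_n|^2\,dx\to0\quad\text{at }t=s_n .
\end{equation}
Set $h_n=v_n(s_n)^{-2}$. By \eqref{dA}, $\cA(h_n)\le\cA(g_n)\to\cA(g)$. By Rellich's theorem and Lemma \ref{lem-cont}, $h_n\to g$ in $L^3_{\rm loc}$. The bound on $\cA(h_n)$ then implies that $\nabla h_n\to\nabla g$ strongly in $L^2$.

For any smooth positive $v$ and $h=v^{-2}$,
\[
5\,\nabla h\otimes\nabla h-\nabla^2(h^2)=4v^{-5}\,\nabla^2v .
\]
For $h=h_n$, the trace-free part of the right-hand side tends to $0$ in $L^1_{\rm loc}$. This follows from \eqref{Ezero} and the Cauchy--Schwarz inequality, because $v_n^{-5}=h_n^{5/2}$ is bounded in $L^1_{\rm loc}$. The left-hand side converges to $5\nabla g\otimes\nabla g-\nabla^2(g^2)$ in the sense of distributions. Hence $v=g^{-1/2}$ satisfies $E=0$. Taking the divergence shows that $\Delta v$ is constant, so $\nabla^2v$ is a constant multiple of the identity. Since $v$ is positive and not constant, $v=c\,(\lambda^2+|x-x_0|^2)$. \qed

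\section{Symmetry breaking}\label{sect-break}

In this section we prove Theorem \ref{thm-break}. We first compare $K_\rad$ and $K$ at the endpoint $\gamma=q+1$.

\subsection{An upper bound for radial functions}

\begin{lemma}\label{lem-rad}
Let $q>\frac{d+2}{d-2}$, so that $\sigma:=\frac{q+1}2-\frac d{d-2}>0$. Then
\[
K_\rad(d,q,q+1)\le1-\frac{\min\{\sigma,\sigma^2\}}{200\,(q+2)^2}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem-dense}, it suffices to consider radial $0\le g\in C_c^\infty$, and after a small perturbation we may assume $g(0)>0$. Since $\cD\ne0$, we may also normalize $\cA(g)=\cB(g^q)=1$.

Write $g(x)=u(t)$ with $t=G(x)\in(0,\infty)$. The image of Lebesgue measure under $G$ is $c_d\,t^{-\kappa}dt$, where $\kappa=\frac{2(d-1)}{d-2}\in(2,4]$. Set
\[
\rho=c_d\,t^{-\kappa}u^q,\qquad Q(t)=\int_t^\infty\rho>0,\qquad\phi(t)=\int_0^tQ\ge tQ(t).
\]
By Newton's theorem, $G*g^q=\phi(G(x))$. In the rest of the proof, integrals without a specified domain and norms are taken on $(0,\infty)$. We have
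\[
\int u'^2=\int Q^2=1,\qquad T:=\int_{\R^d}g^{q+1}=\int\rho u=\int Qu'\le1 .
\]
Let $e=u'-Q$ and $\eps=\|e\|_{L^2}$. Then $T=1-\eps^2/2$, so we need a lower bound on $\eps$.

The function $X=\rho u/Q$ vanishes near $0$ and is $O(1/t)$ at infinity. Using $Q'=-\rho$ and $u'=Q+e$, we compute
\begin{align}
(Xu)'&=(q+2)(\rho u+Xe)+X^2-\kappa Xu/t,\label{P1}\\
(t\rho u)'&=(q+1)(t\rho Q+t\rho e)-(\kappa-1)\rho u.\label{P2}
\end{align}
Integrating \eqref{P1} and using Hardy's inequality $\|u/t\|_{L^2}\le2$, we get
\begin{equation}\label{Xbound}
\|X\|_{L^2}\le(q+2)\eps+8 .
\end{equation}

Consider the locally Lipschitz function $\Psi=X\min\{tQ,u\}$, which tends to $0$ at both ends of $(0,\infty)$. Where $tQ\le u$, we have $\Psi=t\rho u$ and $t\rho\le X$. Where $tQ>u$, we have $\Psi=Xu$ and $Xu/t\le\rho u$. By \eqref{P2} and \eqref{P1} respectively,
\begin{equation}\label{Psi}
\Psi'\ge(q+1)\,\rho\min\{tQ,u\}-(\kappa-1)\,\rho u-(q+2)X|e|\quad\text{a.e.}
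\end{equation}
Since $tQ\le\phi$, we have $\min\{tQ,u\}\ge tQ-(\phi-u)_+$. Integrating by parts,
\[
\int\rho\min\{tQ,u\}\ge\frac12\int Q^2-\int Q\,\big((\phi-u)_+\big)'\ge\frac12-\eps .
\]
We now integrate \eqref{Psi} and use \eqref{Xbound} and $\kappa-1=\frac d{d-2}$. With $z=(q+2)\eps$, this gives $\sigma\le z^2+9z$. Hence $z^2\ge\frac1{100}\min\{\sigma,\sigma^2\}$, and the lemma follows.
\end{proof}

\subsection{Nonradial test functions}

\begin{lemma}\label{lem-tube}
If \eqref{cd1} holds, then $K(d,q,q+1)=1$.
\end{lemma}

\begin{proof}
The Sobolev optimizer $U$ on $\R^k$ with $-\Delta U=U^q$ satisfies $\cA(U)=\cB(U^q)=\int U^{q+1}$. Thus $K(k,q,q+1)=1$.

Let $0\le\varphi\in C_c^\infty(\R^k)$ be nonzero. For $(y,z)\in\R^k\times\R^{d-k}$, set
\[
g_L(y,z)=\varphi(y)\min\{1,(L+1-|z|)_+\}.
\]
Let $\omega_L$ be the volume of the ball of radius $L$ in $\R^{d-k}$. As $L\to\infty$,
\[
\frac{\cA(g_L)}{\omega_L}\to\cA(\varphi),\qquad\frac1{\omega_L}\int_{\R^d}g_L^{q+1}\to\int_{\R^k}\varphi^{q+1}.
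\]
The integral in $z$ of the Green function of $\R^d$ is the Green function of $\R^k$, so $\cB(g_L^q)\le\omega_{L+1}\cB(\varphi^q)$. By Lemma \ref{lem-dense}, it follows that $K(d,q,q+1)\ge K(k,q,q+1)=1$.
\end{proof}

This construction is not available for $d=3$. For large $q$ we use instead the planar Lane--Emden profile, which concentrates as $q\to\infty$ (see \cite{AG}), and wrap it around a sphere of codimension two.

\begin{lemma}\label{lem-ring}
Let $d\ge3$. There is $C=C(d)$ such that $K(d,q,q+1)\ge1-Ce^{-\sqrt q}$ for all large $q$.
\end{lemma}

\begin{proof}
All constants in this proof depend only on $d$.

\medskip\noindent\emph{Step 1: the potential of a ring.}
Write $x=(x',x_d)$ and $r=|x'|$. Let $\Sigma=\{r=1,\ x_d=0\}$ and $\delta=\operatorname{dist}(x,\Sigma)$, and let $P$ be a positive multiple of the Newtonian potential of the surface measure on $\Sigma$. For $y=(y',0)\in\Sigma$ we have $|x-y|^2=\delta^2+r\,|x'/r-y'|^2$. Hence, near $\Sigma$,
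\[
P=r^{-\frac{d-2}2}\,\Pi(\delta^2/r),\qquad
\Pi(\tau)=c\int_0^2(\tau+s^2)^{-\frac{d-2}2}s^{d-3}\Big(1-\frac{s^2}4\Big)^{\frac{d-4}2}ds .
\]
We choose the multiple so that $\Pi'(\tau)=-\frac1{2\tau}+O(|\log\tau|)$ as $\tau\to0$. Then, as $\delta\to0$,
\[
P=-\log\delta+c_0+O(\delta|\log\delta|),\qquad|\nabla P|=\delta^{-1}+O(|\log\delta|).
\]
Away from $\Sigma$, both $P$ and $\nabla P$ are bounded. Therefore $W=e^{2c_0-2P}|\nabla P|^2$ satisfies
\begin{equation}\label{W}
|W-1|\le Ce^{-P/2}\quad\text{in }\R^d\setminus\Sigma .
\end{equation}
Note also that $P^5\in L^{2d/(d+2)}(\R^d)$, and that the flux $J=\int_{\{P=t\}}|\nabla P|$ is the same for all regular values $t>0$.

\medskip\noindent\emph{Step 2: the profile.}
Let $V$ solve $(sV')'=-sV_+^q$ with $V(0)=1$ and $V'(0)=0$. Then $V\ge1-s^2/4$, so $V^q\ge3/4$ for $s\le q^{-1/2}$. Hence $-sV'\ge\frac3{8q}$ for $s\ge q^{-1/2}$, and $V$ has a first zero $s_q\le e^{8q/3}$. The function $f(t)=V(s_qe^{-t})$ is increasing and concave on $[0,\infty)$, and
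\[
-f''=s_q^2\,e^{-2t}f^q,\qquad f(0)=0,\qquad f(\infty)=1,\qquad f'(0)\ge\frac3{8q}.
\]
Let $I=\int_0^\infty f'^2$, so that $I\le f'(0)$. Multiplying the equation by $f$ and by $f'$ and integrating, we find $f'(0)^2=4I/(q+1)$. It follows that $f'(0)\le4/q$, and
\begin{equation}\label{f}
f(t)\le\frac{4t}q,\qquad I\ge\frac9{256\,q}.
\end{equation}

\medskip\noindent\emph{Step 3: the test function.}
Let $q\ge5$ and $g=f(P)$. By the coarea formula and \eqref{f}, $\cA(g)=JI\ge c/q$. Since $g^q\le P^5$, \eqref{HLS} shows that $g\in\cE^q$. As $P$ is harmonic outside $\Sigma$,
\[
-\Delta g=\Lambda Wg^q,\qquad\text{where }\Lambda=e^{-2c_0}s_q^2\le Ce^{6q}.
\]
The equation holds in all of $\R^d$ because $\Sigma$ has zero capacity. With $\psi=\Lambda\,G*g^q$, we therefore have $g-\psi=\Lambda\,G*\big((W-1)g^q\big)$. Considering separately the sets $\{P>\sqrt q\}$ and $\{P\le\sqrt q\}$, we deduce from \eqref{W} and \eqref{f} that
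\[
|W-1|\,g^q\le Ce^{-\sqrt q/2}g^q+C\big(4/\sqrt q\big)^{q-5}P^5 .
\]
Since $G>0$, this implies
\[
\|\nabla(g-\psi)\|_{L^2}\le Ce^{-\sqrt q/2}\|\nabla\psi\|_{L^2}+Ce^{6q}\big(4/\sqrt q\big)^{q-5}.
\]
For large $q$ the last term is at most $e^{-q}$. As $\cA(g)\ge c/q$, we obtain $\|\nabla(g-\psi)\|_{L^2}\le Ce^{-\sqrt q/2}\|\nabla g\|_{L^2}$. Consequently,
\[
1-\frac{\big(\int g^{q+1}\big)^2}{\cA(g)\,\cB(g^q)}=\min_{\tau\in\R}\frac{\|\nabla(g-\tau\psi)\|_{L^2}^2}{\|\nabla g\|_{L^2}^2}\le Ce^{-\sqrt q}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm-break}}

We claim that
\begin{equation}\label{gap}
K_\rad(d,q,q+1)<K(d,q,q+1).
\end{equation}
Under \eqref{cd1} we have $q>\frac{d+2}{d-2}$, and \eqref{gap} follows from Lemmas \ref{lem-rad} and \ref{lem-tube}. For large $q$, Lemma \ref{lem-rad} gives $K_\rad(d,q,q+1)\le1-c/q$, and \eqref{gap} follows from Lemma \ref{lem-ring}. This defines $q_0(d)$.

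Let $\gamma=(1-\theta)(q+1)+\theta\,2^*$ with $0\le\theta<1$. Since $\cD\ne0$, the constants $K$ and $K_\rad$ are suprema of $\int|g|^\gamma$ under the constraints $\cA(g)=\cB(|g|^q)=1$. By the inequalities of H\"older and Sobolev,
\[
K_\rad(d,q,\gamma)\le K_\rad(d,q,q+1)^{1-\theta}\,S^{-\theta2^*/2}.
\]
By \eqref{gap}, there is $g_0\in C_c^\infty$ which satisfies the constraints and $\int|g_0|^{q+1}>K_\rad(d,q,q+1)$. By continuity in $\theta$,
\[
K(d,q,\gamma)\ge\int|g_0|^\gamma>K_\rad(d,q,\gamma)\quad\text{for all small }\theta\ge0 .
\]
For $\theta>0$, optimizers exist by Theorem \ref{thm-known}. Since \eqref{CS} is invariant under translations, none of them is radial about any point. \qed

\section{Existence of an optimizer for Lions' inequality}\label{sect-exist}

In this section we prove Theorem \ref{thm-exist}. Let $d=3$, $q=2$, and
\[
\cF_\mu(g)=\cA(g)+\cB(g^2)-\mu\int|g|^3,\qquad\mu_*=\frac2{K(3,2,3)} .
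\]
Since $\cA+\cB\ge2\sqrt{\cA\cB}$, we have $\cF_{\mu_*}\ge0$, and every nonzero $g$ with $\cF_{\mu_*}(g)\le0$ is an optimizer. We will use the scaling law
\begin{equation}\label{scal}
\cF_\mu\big(\lambda^2g(\lambda\,\cdot)\big)=\lambda^3\cF_\mu(g).
\end{equation}

\medskip\noindent\emph{Step 1: an obstacle problem.}
Let $\mu_n>\mu_*$ tend to $\mu_*$. Take a nonnegative, almost optimal function in $C_c^\infty$ and multiply it by a constant so that $\cA=\cB$. Then $\cF_{\mu_n}$ is negative at this function. By \eqref{scal}, we may assume that the function is at most $1$. Hence, for some radius $L_n$,
\[
\inf\big\{\cF_{\mu_n}(g):\ g\in H^1_0(B_{L_n}),\ 0\le g\le1\big\}<0 .
\]
By the direct method the infimum is attained at some $g_n$, which we extend by $0$. We have $\|g_n\|_{L^\infty}=1$, since otherwise \eqref{scal} with $\lambda$ slightly larger than $1$ would give a better competitor.

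Comparing $g_n$ with $(1-\tau\varphi)g_n$, where $0\le\varphi\in C_c^\infty(\R^3)$ and $\tau\downarrow0$, we obtain
\[
-\Delta(g_n^2)+2|\nabla g_n|^2\le3\mu_n\,g_n^3\le Cg_n^2\quad\text{in the sense of distributions in }\R^3 .
\]
Thus the $H^1$ norms of $g_n$ on unit balls are uniformly bounded. Moreover, the local maximum principle gives $\|g_n^2\|_{L^\infty(B_1(x))}\le C\int_{B_2(x)}g_n^2$ for all $x$. After translating $g_n$ together with its ball, we may assume that $\int_{B_2}g_n^2\ge c>0$. Along a subsequence, $g_n\to g$ weakly in $H^1_{\rm loc}$ and almost everywhere, where $0\le g\le1$ and $g\ne0$. Set $M(\ell)=\int_{B_\ell}g^2$.

\medskip\noindent\emph{Step 2: cutting.}
For an integer $\ell\ge1$, choose Lipschitz functions $\chi_\ell,\eta_\ell\ge0$, with gradients bounded independently of $\ell$, such that
\[
\chi_\ell^2+\eta_\ell^2=1,\qquad\chi_\ell=1\text{ in }B_\ell,\qquad\chi_\ell=0\text{ outside }B_{\ell+1}.
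\]
Write $I_\ell(h)=\iint G(x-y)(\chi_\ell h)^2(x)(\eta_\ell h)^2(y)\,dx\,dy$. Then
\begin{align*}
\cA(g_n)&=\cA(\chi_\ell g_n)+\cA(\eta_\ell g_n)-\int g_n^2\big(|\nabla\chi_\ell|^2+|\nabla\eta_\ell|^2\big),\\
\cB(g_n^2)&=\cB(\chi_\ell^2g_n^2)+\cB(\eta_\ell^2g_n^2)+2I_\ell(g_n).
\end{align*}
Also, $g_n^3(1-\chi_\ell^3-\eta_\ell^3)$ is at most $g_n^2$ and vanishes outside $B_{\ell+1}\setminus B_\ell$. Since $\cF_{\mu_n}(g_n)\le\cF_{\mu_n}(\eta_\ell g_n)$ by minimality, we get
\[
\cF_{\mu_n}(\chi_\ell g_n)+2I_\ell(g_n)\le C\int_{B_{\ell+1}\setminus B_\ell}g_n^2 .
\]
By weak lower semicontinuity and Fatou's lemma,
\begin{equation}\label{cut}
\cF_{\mu_*}(\chi_\ell g)+2I_\ell(g)\le C\big(M(\ell+1)-M(\ell)\big),
\end{equation}
with $C$ independent of $\ell$. Both terms on the left are nonnegative.

\medskip\noindent\emph{Step 3: the mass is finite.}
Let $m_j=M(2^{j+1})-M(2^j)$. For each of the $2^j$ integers $\ell\in[2^j,2^{j+1})$, we have $\chi_\ell=1$ in $B_{2^j}$ and $\eta_\ell=1$ outside $B_{2^{j+1}}$. As $G(x)=\frac1{4\pi|x|}$, this gives $I_\ell(g)\ge c\,2^{-j}M(2^j)\,m_{j+1}$. Summing \eqref{cut} over these $\ell$, we obtain
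\[
M(2^j)\,m_{j+1}\le C\,m_j .
\]
If $M$ were unbounded, we would have $m_{j+1}\le m_j/2$ for all large $j$. Then $\sum_jm_j<\infty$, a contradiction. Hence $g\in L^2(\R^3)$.

\medskip\noindent\emph{Step 4: conclusion.}
Since $0\le g\le1$, we also have $g\in L^3(\R^3)$. The right-hand side of \eqref{cut} tends to $0$ as $\ell\to\infty$. By Fatou's lemma and dominated convergence,
\[
\cA(g)+\cB(g^2)\le\mu_*\int g^3<\infty .
\]
Thus $g\in\cE^2(\R^3)\cap H^1(\R^3)\cap L^\infty(\R^3)$ is an optimizer. \qed

\begin{thebibliography}{99}

\bibitem{AG} Adimurthi and M. Grossi, \emph{Asymptotic estimates for a two-dimensional problem with polynomial nonlinearity}, Proc. Amer. Math. Soc. \textbf{132} (2004), 1013--1019.

\bibitem{BE} D. Bakry and M. \'Emery, \emph{Diffusions hypercontractives}, S\'eminaire de probabilit\'es XIX, Lecture Notes in Math. 1123, Springer, 1985, 177--206.

\bibitem{BFV} J. Bellazzini, R. L. Frank, and N. Visciglia, \emph{Maximizers for Gagliardo--Nirenberg inequalities and related non-local problems}, Math. Ann. \textbf{360} (2014), 653--673.

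\bibitem{BGMMV} J. Bellazzini, M. Ghimenti, C. Mercuri, V. Moroz, and J. Van Schaftingen, \emph{Sharp Gagliardo--Nirenberg inequalities in fractional Coulomb--Sobolev spaces}, Trans. Amer. Math. Soc. \textbf{370} (2018), 8285--8310.

\bibitem{CCL} E. A. Carlen, J. A. Carrillo, and M. Loss, \emph{Hardy--Littlewood--Sobolev inequalities via fast diffusion flows}, Proc. Natl. Acad. Sci. USA \textbf{107} (2010), 19696--19701.

\bibitem{CDSS} I. Catto, J. Dolbeault, O. S\'anchez, and J. Soler, \emph{Existence of steady states for the Maxwell--Schr\"odinger--Poisson system: exploring the applicability of the concentration-compactness principle}, Math. Models Methods Appl. Sci. \textbf{23} (2013), 1915--1938.

\bibitem{CG} O. Chodosh and M. Gianocca, \emph{No compromise in the liquid drop model}, arXiv:2608.11517.

\bibitem{DD} M. del Pino and J. Dolbeault, \emph{Best constants for Gagliardo--Nirenberg inequalities and applications to nonlinear diffusions}, J. Math. Pures Appl. \textbf{81} (2002), 847--875.

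\bibitem{dPS} M. del Pino and M. S\'aez, \emph{On the extinction profile for solutions of $u_t=\Delta u^{(N-2)/(N+2)}$}, Indiana Univ. Math. J. \textbf{50} (2001), 611--628.

\bibitem{Dol} J. Dolbeault, \emph{Sobolev and Hardy--Littlewood--Sobolev inequalities: duality and fast diffusion}, Math. Res. Lett. \textbf{18} (2011), 1037--1050.

\bibitem{FKN} R. L. Frank, R. Killip, and P. T. Nam, \emph{Nonexistence of large nuclei in the liquid drop model}, Lett. Math. Phys. \textbf{106} (2016), 1033--1036.

\bibitem{FL} R. L. Frank and E. H. Lieb, \emph{A compactness lemma and its application to the existence of minimizers for the liquid drop model}, SIAM J. Math. Anal. \textbf{47} (2015), 4436--4450.

\bibitem{GPV} V. Georgiev, F. Prinari, and N. Visciglia, \emph{On the radiality of constrained minimizers to the Schr\"odinger--Poisson--Slater energy}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{29} (2012), 369--376.

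\bibitem{HP} M. A. Herrero and M. Pierre, \emph{The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$}, Trans. Amer. Math. Soc. \textbf{291} (1985), 145--158.

\bibitem{IR} I. Ianni and D. Ruiz, \emph{Ground and bound states for a static Schr\"odinger--Poisson--Slater problem}, Commun. Contemp. Math. \textbf{14} (2012), 1250003.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, and N. N. Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.

\bibitem{Lieb} E. H. Lieb, \emph{Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}, Ann. of Math. \textbf{118} (1983), 349--374.

\bibitem{Lions} P.-L. Lions, \emph{Solutions of Hartree--Fock equations for Coulomb systems}, Comm. Math. Phys. \textbf{109} (1987), 33--97.

\bibitem{LO} J. Lu and F. Otto, \emph{Nonexistence of a minimizer for Thomas--Fermi--Dirac--von Weizs\"acker model}, Comm. Pure Appl. Math. \textbf{67} (2014), 1605--1617.

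\bibitem{MN1} A. Mallick and H.-M. Nguyen, \emph{Gagliardo--Nirenberg and Caffarelli--Kohn--Nirenberg interpolation inequalities associated with Coulomb--Sobolev spaces}, J. Funct. Anal. \textbf{283} (2022), 109662.

\bibitem{MN2} A. Mallick and H.-M. Nguyen, \emph{Gagliardo--Nirenberg inequalities in fractional Coulomb--Sobolev spaces for radial functions}, arXiv:2406.06926.

\bibitem{MMV} C. Mercuri, V. Moroz, and J. Van Schaftingen, \emph{Groundstates and radial solutions to nonlinear Schr\"odinger--Poisson--Slater equations at the critical frequency}, Calc. Var. Partial Differential Equations \textbf{55} (2016), Art. 146.

\bibitem{Obata} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. \textbf{6} (1971), 247--258.

\bibitem{Ruiz} D. Ruiz, \emph{On the Schr\"odinger--Poisson--Slater system: behavior of minimizers, radial and nonradial cases}, Arch. Ration. Mech. Anal. \textbf{198} (2010), 349--368.

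\bibitem{Ye} R. Ye, \emph{Global existence and convergence of Yamabe flow}, J. Differential Geom. \textbf{39} (1994), 35--50.

\end{thebibliography}

\end{document}
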